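\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{esint}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\lap}{\Delta}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Calder\'on--Zygmund estimates for the $p$-Poisson equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
\textsf{For the equation
$$
\lap_p v=h,\quad h\in L^q,\quad 2<q<\infty,
$$
in the plane, we determine exactly which of the fields $|\nabla v|^{s-1}\nabla v$ must belong to $W^{1,q}_{\loc}$. The \emph{flux} does so for every $q$ when $p\geq2$, and the \emph{gradient} does so when $p\leq2$. For bounded $h$ their derivatives are in BMO. In higher dimensions the flux estimate for all $q$ is equivalent to a Liouville theorem, which we prove for $2<p\leq 17/8$. This also settles the $C^{p'}$ conjecture in that range, in every dimension.}
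\end{abstract}

\section{Introduction}
When $\lap v\in L^q$ with $q>n$, the H\"older continuity of $\nabla v$ is a by-product of a stronger fact: by the theorem of Calder\'on and Zygmund, all the second derivatives lie in $L^q$. We prove the corresponding stronger fact for the $p$-Poisson equation
\begin{equation}\label{eq:main}
\lap_p v\equiv\div(|\nabla v|^{p-2}\nabla v)=h,\qquad 1<p<\infty,
\end{equation}
in a domain $\Omega\subset\R^n$, our main case being $n=2$. Solutions are weak solutions in $W^{1,p}_{\loc}(\Omega)$. We start from the following known regularity.

\begin{prop}\label{prop:known} Let $\lap_pv=h$ in $B_1\subset\R^n$.
\begin{enumerate}
\item[(i)] If $h\in L^q(B_1)$ with $n<q\leq\infty$, then $v\in C^{1,\gamma}_{\loc}(B_1)$ for some $\gamma=\gamma(n,p,q)\in(0,1)$. For $r<1$ and $t>0$,
$$
\|\nabla v\|_{C^\gamma(B_r)}\leq C(n,p,q,r,t)\Big(\|\nabla v\|_{L^t(B_1)}+\|h\|_{L^q(B_1)}^{\frac1{p-1}}\Big).
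$$
\item[(ii)] If $h\in L^2(B_1)$ and $p\geq\frac{2n}{n+2}$, then the flux $|\nabla v|^{p-2}\nabla v$ belongs to $W^{1,2}_{\loc}(B_1)$.
\end{enumerate}
\end{prop}
For (i) see \cite{DiB83,Tol84,Lie93}; the passage from $t=p$ to any $t>0$ is the usual interpolation. Part (ii) is due to Cianchi and Maz'ya \cite{CM18}; for this formulation see \cite{ACF23}. Throughout, for an exponent $s>0$ we write
$$
V=|\nabla v|^{s-1}\nabla v,\qquad g=|\nabla v|^{s-p+1}h .
$$
For $s=p-1$ the field $V$ is the flux and $g=h$. For $s=1$ it is the gradient. We write $\fint$ for averages, and $[\,\cdot\,]_{\BMO(B)}$ for the supremum of the mean oscillations over balls contained in $B$.

In the plane, Iwaniec and Manfredi \cite{IM89} showed that the regularity of $p$-harmonic functions is governed by the number
$$
\kappa=\frac{p+\sqrt{p^2+12(p-1)}}{6(p-1)} .
$$
Note that $\kappa>1$ for $p<2$, and $(p-1)\kappa>1$ for $p>2$. For $h\in L^q$, $2<q<\infty$, Lindgren and Lindqvist \cite{LL17} proved that $\nabla v$ is H\"older continuous with exponent $1-2/q$ if $p<2$, and with exponent $(1-2/q)/(p-1)$ if $p>2$. For $q=\infty$ they obtained every smaller exponent. Ara\'ujo, Teixeira and Urbano \cite{ATU17} then reached the endpoint $1/(p-1)$ for $p>2$. This is the planar case of the $C^{p'}$ conjecture.

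Less is known about a full derivative. Balci, Diening and Weimar \cite{BDW20} transferred Besov smoothness of order less than one to the planar flux when $p\geq2$. Sobolev estimates with a prescribed large $q$ hold when $p$ is close to $2$, the closeness depending on $q$; see \cite{MRS16,GM23}. Very recently De Filippis, Kuusi and Mingione \cite{DKM26} proved, in every dimension, that the flux is in $W^{1,q}_{\loc}$ for $1<q<2+\sigma_0$, with a small $\sigma_0>0$ coming from Gehring's lemma. They also observed that this fails for large $q$ when $p<2$. For $h=0$, uniform higher order estimates in the plane are due to Manfredi, Sobral, Teixeira and Urbano \cite{MSTU26}.

Two examples limit what can be true. First, there is a non-constant $p$-harmonic function in $\R^2$ which is homogeneous of degree $1+\kappa$, see \cite{IM89}. Its field $V$ is homogeneous of degree $s\kappa$, so that $|DV|\geq s\kappa|V|/|x|$. Hence $V\notin W^{1,q}_{\loc}$ if $s\kappa\leq1-2/q$. Second, let $a(t)$ be the distance from $t$ to the set $\{0\}\cup\{\sum_{i\geq j}\ell_i:j\geq2\}$, where $\ell_i=1/(i\log^2i)$. The function
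$$
v(x_1,x_2)=\int_0^{x_1}a(t)^{\frac1{p-1}}\,dt
$$
has $|\lap_pv|=|a'|\leq1$. If $s<p-1$, then $V=(a^{s/(p-1)},0)$ is not even in $W^{1,1}_{\loc}$, because $\sum\ell_i^{s/(p-1)}=\infty$. Our main result is that for finite $q$ there is no other obstruction.

\begin{thm}\label{thm:main} Let $n=2$, $1<p<\infty$, $2<q\leq\infty$ and
\begin{equation}\label{eq:range}
s\geq p-1,\qquad s\kappa>1-\frac2q .
\end{equation}
Suppose that $\lap_pv=h$ in $\Omega$, $h\in L^q_{\loc}(\Omega)$ and $B_{2R}\Subset\Omega$.
\begin{enumerate}
\item[(a)] If $q<\infty$, then $V\in W^{1,q}_{\loc}(\Omega)$ and, for every constant vector $\xi$,
\begin{equation}\label{eq:CZ}
\Big(\fint_{B_R}|DV|^q\Big)^{\frac1q}\leq C\Big(\fint_{B_{2R}}|g|^q\Big)^{\frac1q}+\frac CR\Big(\fint_{B_{2R}}|V-\xi|^2\Big)^{\frac12}.
\end{equation}
\item[(b)] If $q=\infty$, then
\begin{equation}\label{eq:BMO}
[DV]_{\BMO(B_R)}\leq\frac CR\Big(\|\nabla v\|_{L^\infty(B_{2R})}+\big(R\|h\|_{L^\infty(B_{2R})}\big)^{\frac1{p-1}}\Big)^s .
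\end{equation}
\end{enumerate}
Here $C=C(p,q,s)$. For $q<\infty$, both conditions in \eqref{eq:range} are necessary.
\end{thm}

The choices $s=p-1$ and $s=1$ deserve to be spelled out.

\begin{cor}\label{cor:main} Let $\lap_pv=h\in L^q_{\loc}$ in the plane.
\begin{enumerate}
\item[(i)] If $p>2$, then $|\nabla v|^{p-2}\nabla v\in W^{1,q}_{\loc}$ for every $2<q<\infty$. For $q=\infty$ its derivatives are in $\BMO_{\loc}$.
\item[(ii)] If $p<2$, then $v\in W^{2,q}_{\loc}$ for every $2<q<\infty$. For $q=\infty$ we have $D^2v\in\BMO_{\loc}$, so that $\nabla v$ is locally log-Lipschitz.
\item[(iii)] If $p<2<q<\infty$, then the flux of every solution is in $W^{1,q}_{\loc}$ if and only if
$$
q<\frac{12}{6-p-\sqrt{p^2+12(p-1)}} .
$$
\end{enumerate}
\end{cor}

The H\"older exponents of \cite{LL17} follow from (i) and (ii) by Morrey's embedding. Together with \cite{DKM26}, part (i) gives the flux estimate in the whole range $1<q<\infty$. One cannot replace BMO by $L^\infty$: near the origin, $v=x_1+x_1x_2\log(1/|x|)$ has bounded $\lap_pv$ and unbounded $DV$. For $q=\infty$ the examples above leave only the borderline $s\kappa=1$, $p<2$, undecided.

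In higher dimensions the following exponent takes the place of $\kappa$.

\begin{definition}\label{def:alpha} We denote by $\alpha_*=\alpha_*(n,p)$ the supremum of those $\alpha\geq0$ for which every solution of $\lap_pu=0$ in $\R^n$ with $|\nabla u(x)|\leq C(1+|x|)^\alpha$ is affine.
\end{definition}
Proposition \ref{prop:known}(i), applied in large balls, shows that $\alpha_*>0$.

\begin{thm}\label{thm:high} Let $n\geq3$, $p>2$ and $s=p-1$. The constants may now depend on $n$.
\begin{enumerate}
\item[(a)] Assertion (a) of Theorem \ref{thm:main} holds for all $2<q<\infty$ if and only if $\alpha_*\geq1/(p-1)$.
\item[(b)] If $\alpha_*>1/(p-1)$ and $h$ is locally bounded, then \eqref{eq:BMO} holds and $\nabla v\in C^{1/(p-1)}_{\loc}$.
\item[(c)] If $2<p\leq17/8$, then $\alpha_*>1/(p-1)$ in every dimension.
\end{enumerate}
\end{thm}

The H\"older estimate in (b) is essentially the transfer principle of \cite{ATU18}. Lee and Lee \cite{LeL26} proved the $C^{p'}$ conjecture for $2<p<2+\e_n$; see also \cite{Sh26} on $p$-harmonic functions with $p$ near $2$. Part (c) gives an explicit interval that does not depend on $n$. Ma, Wang and Zhu proved the conjecture for $p\geq p_0(n)$ in \cite{MWZ26a}. In \cite[Theorem 2.2]{MWZ26b} they showed that, for given $n$ and $p$, it is equivalent to a uniform $C^{1,\beta}$ estimate for $p$-harmonic functions with some $\beta>1/(p-1)$. Such an estimate implies $\alpha_*\geq\beta$. Thus \eqref{eq:CZ} and \eqref{eq:BMO} hold whenever the conjecture does, in particular for large $p$. We have not been able to prove $\alpha_*\geq1/(p-1)$ for all $p>2$ when $n\geq3$. No recent preprint is used in the proofs.

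Our method is to regard \eqref{eq:main} as a linear first order system for $V$, whose coefficients depend only on the direction of $V$. They are discontinuous at the critical points, so the linear $L^q$ theory does not apply. However, the $L^2$ estimate holds for arbitrary measurable directions, and along a sequence of solutions the directions converge wherever the limit has a non-zero derivative. This yields \emph{strong} convergence of $DV$ when $g\to0$. A level set argument in the manner of Caffarelli and Peral \cite{CP98} then transfers the integrability of $DV$ from $p$-harmonic functions, for which we derive it from a Liouville theorem.

\section{The equation as a first order system}
From now on we assume that one of the following holds:
\begin{equation}\label{eq:standing}
\begin{aligned}
&n=2,\quad s\geq p-1,\quad h\in L^q_{\loc}\text{ for some }q>2;\\
&n\geq3,\quad s=p-1\geq1,\quad h\in L^2_{\loc}.
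\end{aligned}
\end{equation}
For a unit vector $e$ and $t>0$, consider the space of matrices
$$
\cS^t_e=\big\{(I+(t-1)e\otimes e)H:\ H=H^T,\ \tr H+(p-2)He\cdot e=0\big\}.
$$
The matrices in $\cS_e^{p-1}$ are trace free. Let $\Pi_e$ be the orthogonal projection onto the orthogonal complement of $\cS^s_e$. It depends smoothly on $e$. We put
$$
Q(M)=\tr(M^2)-(\tr M)^2,\qquad s_0=\frac{(n-2)(p-1)}{2(n-1)} .
$$
Thus $s>s_0$, and $s_0=0$ in the plane. The \emph{direction} of a field $W$ is $W/|W|$ where $W\neq0$, and some fixed unit vector where $W=0$. We often use that $DW=0$ a.e.\ on $\{W=0\}$.

\begin{lemma}\label{lem:cacc} If $t>s_0$, then $Q(M)\geq c|M|^2$ for $M\in\cS^t_e$, where $c=c(n,p,t)>0$. Moreover, for every measurable unit vector field $e$, every $W\in W^{1,2}_{\loc}$ and every test function $\eta$,
\begin{equation}\label{eq:cacc}
\int\eta^2|DW|^2\leq C\int\eta^2|\Pi_eDW|^2+C\int|\nabla\eta|^2|W|^2 .
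\end{equation}
\end{lemma}
\begin{proof} In an orthonormal basis beginning with $e$, a matrix in $\cS^t_e$ has the form
$$
M=\begin{pmatrix}ta&tb^T\\ b&K\end{pmatrix},\qquad K=K^T,\quad \tr K=-(p-1)a .
$$
If $K_0$ is the trace free part of $K$, then $|K|^2=|K_0|^2+(p-1)^2a^2/(n-1)$, and so
$$
Q(M)=2t|b|^2+|K_0|^2+2(p-1)(t-s_0)a^2 .
$$
This proves the first claim. Taking $t=s$ and using Young's inequality, we get $Q(M)\geq c|M|^2-C|\Pi_eM|^2$ for all matrices $M$. Two integrations by parts and density show that $\int Q(D\varphi)=0$ for compactly supported $\varphi\in W^{1,2}$. With $\varphi=\eta W$ this gives
\begin{equation}\label{eq:null}
\int\eta^2Q(DW)\leq C\int\big(|\eta||\nabla\eta||W||DW|+|\nabla\eta|^2|W|^2\big),
\end{equation}
and \eqref{eq:cacc} follows.
\end{proof}

\begin{lemma}\label{lem:system} Let $\lap_pv=h$ and let $e$ be the direction of $V$. Then $V\in W^{1,2}_{\loc}$ and $|\Pi_eDV|\leq\frac{s}{p-1}|g|$ a.e.
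\end{lemma}
\begin{proof} The flux $A$ is in $W^{1,2}_{\loc}$. Either $V=A$, or $A$ is continuous and $V$ is a $C^1$ function of $A$. Hence $V\in W^{1,2}_{\loc}$. We claim that a.e.\ on $\{A\neq0\}$ there is a \emph{symmetric} matrix $H$ with
$$
DA=|\nabla v|^{p-2}(I+(p-2)e\otimes e)H,\qquad DV=|\nabla v|^{s-1}(I+(s-1)e\otimes e)H .
$$
Write $\nabla v=\Phi(A)$, where $\Phi(\zeta)=|\zeta|^{\frac{2-p}{p-1}}\zeta$, and let $H=D\Phi(A)DA$. Only the symmetry needs proof. If $\nabla v$ is continuous, then $v\in W^{2,2}_{\loc}$ in the open set $\{A\neq0\}$ and $H=D^2v$. Otherwise $p\geq2$. At almost every $x$ the quotients $(A(x+ry)-A(x))/r$ converge to $DA(x)y$ in $L^1(B_1)$ as $r\to0$; see \cite[Section 6.1]{EG92}. If $A(x)\neq0$, then $|\Phi(\zeta)-\Phi(A(x))|\leq C_x|\zeta-A(x)|$ for all $\zeta$. Hence $(\nabla v(x+ry)-\nabla v(x))/r\to Hy$ in $L^1(B_1)$. A limit of gradients is a gradient, so $H$ is symmetric.

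Now $\tr DA=h$ reads $\tr H+(p-2)He\cdot e=|\nabla v|^{2-p}h$. Therefore
$$
DV-\frac{s}{p-1}\,g\,e\otimes e\in\cS^s_e .\qedhere
$$
\end{proof}

In the homogeneous case the exponent $s$ can be changed. For $p$-harmonic functions the next lemma is the known weighted Hessian estimate, see \cite{DPZZ20,Sar22}. We also need it for fields that are not yet known to come from a $p$-harmonic function.

\begin{lemma}\label{lem:weights} Let $W\in W^{1,2}_{\loc}$ have direction $e$, and suppose that $DW\in\cS^s_e$ a.e. Let $t>s_0$, and assume that $t\leq s$ or that $W$ is locally bounded. Then $W_t=|W|^{\frac ts-1}W$ is in $W^{1,2}_{\loc}$, $DW_t\in\cS^t_e$ a.e., and
$$
\int\eta^2|DW_t|^2\leq C\int|\nabla\eta|^2|W_t|^2 .
$$
\end{lemma}
\begin{proof} The field $W^\e=\max(|W|,\e)^{\frac ts-1}W$ is in $W^{1,2}_{\loc}$. By the chain rule, $DW^\e\in\cS^s_e$ a.e.\ on $\{|W|\leq\e\}$ and $DW^\e\in\cS^t_e$ a.e.\ on $\{|W|>\e\}$. So $Q(DW^\e)\geq c|DW^\e|^2$ with $c$ independent of $\e$, and \eqref{eq:null} gives the estimate for $W^\e$. As $\e\to0$ we have $W^\e\to W_t$ in $L^2_{\loc}$, and the estimate passes to the limit. Finally, $DW_t=DW^\e$ a.e.\ on $\{|W|>\e\}$.
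\end{proof}

\section{Liouville theorems for the homogeneous equation $\lap_pu=0$}
The sharp Liouville theorem in the plane is known; see \cite{MSTU26} for $p<2$, from which the case $p>2$ follows by passing to the conjugate function. We include a short proof by the hodograph method of \cite{IM89}, applied at infinity.

\begin{prop}\label{prop:plane} $\alpha_*(2,p)=\kappa$.
\end{prop}
\begin{proof} The homogeneous solution of degree $1+\kappa$ shows that $\alpha_*\leq\kappa$. Let $u$ be an entire solution, not affine, with $|\nabla u(z)|\leq C(1+|z|)^\alpha$. We must show that $\alpha\geq\kappa$.

In the plane $Q=-2\det$. Hence Lemmas \ref{lem:cacc}--\ref{lem:weights} with $t=1$ contain the fact, due to \cite{BI87}, that $f=u_{x_1}-iu_{x_2}$ is quasiregular. By the Stoilow factorization, $f=P\circ\chi$, where $P$ is entire and $\chi$ is a quasiconformal homeomorphism of the plane. For some $K$ and all large $|z|$ we have $C^{-1}|z|^{1/K}\leq|\chi(z)|\leq C|z|^K$; see \cite{AIM09}. So $P$ is a polynomial, of degree $N\geq1$. Near infinity we can therefore write $f=\omega^N$, where $z\mapsto\omega$ is a quasiconformal homeomorphism between neighbourhoods of infinity. Put $\omega=e^{(t-i\theta)/N}$, so that
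$$
u_{x_1}+iu_{x_2}=e^{t+i\theta}.
$$
The inverse map $z(t,\theta)$ is defined for large $t$, belongs to $W^{1,2}_{\loc}$ and has period $2\pi N$ in $\theta$. It tends to infinity with $t$, and $|z|\leq Ce^{Kt}$. For large $t$ the closed curve $z(t,\cdot)$ has winding number $-1$ about the origin.

Write $z=(X+iY)e^{i\theta}$. Almost everywhere, the derivative of $z$ with respect to $\nabla u$ is the symmetric matrix $G=(D^2u)^{-1}$. In the frame $e^{i\theta},ie^{i\theta}$ the equation reads $G_{11}+(p-1)G_{22}=0$, while
$$
X_t=e^tG_{11},\quad Y_t=e^tG_{21},\quad X_\theta-Y=e^tG_{12},\quad Y_\theta+X=e^tG_{22}.
$$
Thus
$$
X_t=-(p-1)(X+Y_\theta),\qquad Y_t=X_\theta-Y .
$$
This is an elliptic system with constant coefficients, so $X$ and $Y$ are smooth. Expand $(X,Y)$ in the modes $e^{i\nu\theta}$, where $\nu=k/N$ and $k\in\mathbb Z$. The mode $k=0$ decays. For $k\neq0$ the coefficient is a combination of the two vectors $e^{\lambda t}(\lambda+1,i\nu)$ with
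$$
(\lambda+1)(\lambda+p-1)=(p-1)\nu^2 .
$$
The smaller root is negative. The larger root $\lambda(\nu)$ increases to infinity with $|\nu|$, and
$$
\lambda(1)=0,\qquad\lambda(2)=1/\kappa .
$$
Since $|z|\leq Ce^{Kt}$, the larger root is absent for large $|k|$. The sum of these modes stays bounded as $t\to\infty$, because it converges absolutely at a fixed $t$. Since $z\to\infty$, there is a largest $\nu=k/N>1$ for which the root $\lambda=\lambda(\nu)$ is present. Uniformly in $\theta$,
$$
X+iY=c\,e^{\lambda t}\big[(\lambda+1)\cos(\nu\theta+\theta_0)-i\nu\sin(\nu\theta+\theta_0)+o(1)\big],\qquad c>0 .
$$
The winding number of $z(t,\cdot)$ is therefore $N-k$. Hence $k=N+1$, $\nu\leq2$ and $\lambda\leq1/\kappa$. This means that $|z|\leq C|\nabla u(z)|^{1/\kappa}$ for large $|z|$, and so $\alpha\geq\kappa$.
\end{proof}

In higher dimensions we use Gaussian averages, somewhat as in Poon's frequency function \cite{Poo96}. The dimension then disappears from the computation.

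\begin{prop}\label{prop:gauss} If $2<p\leq17/8$ and $n\geq2$, then
$$
\alpha_*(n,p)\geq1-c_0(p-2)>\frac1{p-1},\qquad\text{where } c_0=\frac{57}{100}+\frac1\pi<\frac89 .
$$
\end{prop}
\begin{proof} Put $\sigma=p-2$. The second inequality holds because $\frac89\sigma\leq\sigma/(1+\sigma)$ for $\sigma\leq1/8$. Let $u$ be an entire solution with $|\nabla u(x)|\leq C(1+|x|)^\alpha$, where $\alpha<1-c_0\sigma$. Since $s_0<1$, Lemma \ref{lem:weights} with $t=1$ shows that $u\in W^{2,2}_{\loc}$ and that $\int_{B_R}|D^2u|^2$ grows at most polynomially. It also shows that $U(x)=e^{-\tau}u(e^\tau x)$ satisfies, for every $\tau\in\R$,
$$
\lap U=-\sigma\,D^2U\,e\cdot e\quad\text{a.e.},
$$
where $e$ is a measurable unit vector field.

Norms and inner products in this proof are those of $L^2(\mu)$, with $\mu$ the standard Gaussian measure. By the polynomial bounds, $U$ belongs to $W^{2,2}(\mu)$, the domain of $\cL=x\cdot\nabla-\lap$. Also, $\tau\mapsto U$ is a $C^1$ curve in $W^{1,2}(\mu)$, and
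$$
\partial_\tau U=x\cdot\nabla U-U=(\cL-1)U+\lap U .
$$
Let $U=\sum U_k$ be the Hermite expansion, so that $\cL U_k=kU_k$. The gradients of the $U_k$ are mutually orthogonal, as are their Hessians, and
$$
\|\nabla U_k\|^2=k\|U_k\|^2,\qquad\|D^2U_k\|^2=k(k-1)\|U_k\|^2 .
$$
Let $H$ be the constant matrix $D^2U_2$. Put $Z=\sum_{k\geq3}U_k$ and $y=\|D^2Z\|$. Then $\cL U_2=Hx\cdot x-\tr H$ and
$$
\|\nabla U_2\|^2=|H|^2,\quad\|\cL U_2\|^2=2|H|^2,\quad\|\nabla Z\|^2\leq\tfrac12y^2,\quad\|\cL Z\|^2\leq\tfrac32y^2 .
$$
We define
$$
E(\tau)=\|\nabla U_2\|^2+\tfrac{10}3\|\nabla Z\|^2,\qquad\Psi=\cL U_2+\tfrac{10}3\cL Z .
$$
Then $E\leq|H|^2+\frac53y^2$, $\|\Psi\|^2\leq2|H|^2+\frac{50}3y^2$, and
\begin{equation}\label{eq:Eprime}
\tfrac12E'=\langle\Psi,\partial_\tau U\rangle=|H|^2+\tfrac{10}3y^2-\sigma\langle\Psi,He\cdot e\rangle-\sigma\langle\Psi,D^2Z\,e\cdot e\rangle .
\end{equation}

To estimate the third term, let $m+d$ and $m-d$ be the largest and the smallest eigenvalue of $H$. Choose coordinates in which they belong to the $x_1$-axis and the $x_2$-axis. Then $He\cdot e=m+d\phi$ with $|\phi|\leq1$, and $\langle\Psi,m\rangle=0$. The function $\psi=(x_1^2-x_2^2)/2$ is a product of two independent standard Gaussians, whence
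$$
\|\psi\|=1,\qquad\langle\psi,\phi\rangle\leq\int|\psi|\,d\mu=\frac2\pi .
$$
Moreover, $\langle\Psi,\psi\rangle=\langle\cL U_2,\psi\rangle=2d$. The largest eigenvalue of the quadratic form $\langle\cdot,\psi\rangle\langle\cdot,\phi\rangle$ is $\frac12(\|\psi\|\|\phi\|+\langle\psi,\phi\rangle)$. Consequently
$$
\langle\Psi,He\cdot e\rangle=\tfrac12\langle\Psi,\psi\rangle\langle\Psi,\phi\rangle\leq\tfrac12\Big(\tfrac12+\tfrac1\pi\Big)\|\Psi\|^2 .
$$
For the last term in \eqref{eq:Eprime} we use
$$
\langle\Psi,D^2Z\,e\cdot e\rangle\leq y\|\Psi\|\leq\tfrac7{200}\|\Psi\|^2+\tfrac{50}7y^2 .
$$
The sum of the two bounds is $\frac{c_0}2\|\Psi\|^2+\frac{50}7y^2$. Hence
\begin{align*}
\tfrac12E'&\geq(1-c_0\sigma)|H|^2+\Big(\tfrac{10}3-\sigma\big(\tfrac{25}3c_0+\tfrac{50}7\big)\Big)y^2\\
&\geq(1-c_0\sigma)\big(|H|^2+\tfrac53y^2\big)\geq(1-c_0\sigma)E .
\end{align*}
In the middle step we used $\sigma(\frac{20}3c_0+\frac{50}7)\leq\frac18(\frac{160}{27}+\frac{50}7)<\frac53$. Thus $E(\tau)\geq E(0)e^{2(1-c_0\sigma)\tau}$ for $\tau\geq0$. On the other hand, $E(\tau)\leq\frac{10}3\|\nabla U\|^2\leq Ce^{2\alpha\tau}$. So $E(0)=0$, and $u$ is affine.
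\end{proof}

\section{The second derivatives when the gradient is small}
The first two results of this section follow the scheme of Lindgren and Lindqvist \cite{LL17}. A blow-up controls the solution down to the scale determined by $|\nabla v(0)|$. Below that scale the equation is uniformly elliptic.

\begin{lemma}\label{lem:growth} Let $0<\alpha<\alpha_*$. Suppose that $\lap_pv=h$ and $|\nabla v|\leq1$ in $B_1$. Assume either that $h=0$, or that $|h|\leq1$ and $\alpha\leq1/(p-1)$. Then, with $C=C(n,p,\alpha)$,
$$
\sup_{B_r}|\nabla v|\leq C\big(|\nabla v(0)|+r^\alpha\big),\qquad0<r\leq1 .
$$
\end{lemma}
\begin{proof} If not, there are such solutions $v_j$ and numbers $\delta_j>|\nabla v_j(0)|$ with
$$
K_j=\sup_{0<r\leq1}\frac{S_j(r)}{\delta_j+r^\alpha}\to\infty,\qquad S_j(r)=\sup_{B_r}|\nabla v_j| .
$$
Choose $r_j$ with $S_j(r_j)\geq\frac12K_j(\delta_j+r_j^\alpha)$. Since $S_j\leq1$, we have $r_j\to0$. The functions
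$$
u_j(x)=\frac{v_j(r_jx)-v_j(0)}{r_jS_j(r_j)}
$$
satisfy
$$
\sup_{B_1}|\nabla u_j|=1,\qquad|\nabla u_j(0)|\leq\frac2{K_j},\qquad\sup_{B_R}|\nabla u_j|\leq2R^\alpha\quad(1\leq R\leq1/r_j).
$$
Either $\lap_pu_j=0$, or $|\lap_pu_j|\leq(2/K_j)^{p-1}r_j^{1-\alpha(p-1)}\to0$. By Proposition \ref{prop:known}, a subsequence converges in $C^1_{\loc}(\R^n)$ to a $p$-harmonic function $u$. It is affine, since $\alpha<\alpha_*$. This is incompatible with $\nabla u(0)=0$ and $\sup_{B_1}|\nabla u|=1$.
\end{proof}

\begin{cor}\label{cor:rescale} In the situation of Lemma \ref{lem:growth}, suppose that $\rho=|\nabla v(0)|^{1/\alpha}>0$, and put $\tilde v(x)=\rho^{-1-\alpha}(v(\rho x)-v(0))$. There is $\tau=\tau(n,p,\alpha)\in(0,1/4)$ such that in $B_{2\tau}$ we have $|\nabla\tilde v|\geq1/2$ and $|\lap_p\tilde v|\leq1$, and
$$
\|\nabla\tilde v\|_{C^\gamma(B_{2\tau})}\leq C,\qquad\|D^2\tilde v\|_{L^k(B_\tau)}\leq C_k\quad\text{for all }k<\infty .
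$$
If $h=0$, then
\begin{equation}\label{eq:pointwise}
|D^2v(0)|\leq C|\nabla v(0)|^{1-\frac1\alpha}.
\end{equation}
\end{cor}
\begin{proof} In $B_1$ we have $|\nabla\tilde v|\leq C$ and $|\lap_p\tilde v|\leq1$, and $|\nabla\tilde v(0)|=1$. Proposition \ref{prop:known} gives the H\"older bound, and hence $\tau$. In $B_{2\tau}$ the function $\tilde v$ is a $W^{2,2}$ solution of
\begin{equation}\label{eq:nondiv}
\lap\tilde v+(p-2)D^2\tilde v\,e\cdot e=|\nabla\tilde v|^{2-p}\lap_p\tilde v,\qquad e=\frac{\nabla\tilde v}{|\nabla\tilde v|}.
\end{equation}
This is a uniformly elliptic linear equation with H\"older continuous coefficients and bounded right-hand side. The $L^k$ bounds follow from \cite[Chapter 9]{GT01}. If $h=0$, the Schauder estimates give $|D^2\tilde v(0)|\leq C$, which is \eqref{eq:pointwise}.
\end{proof}

A bound of the type \eqref{eq:pointwise} also appears in \cite[Lemma 4.1]{MWZ26b}. Combined with Lemma \ref{lem:weights}, it gives a reverse H\"older inequality. Let us call $m\in(2,\infty)$ \emph{admissible} if
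\begin{equation}\label{eq:adm}
sm-\frac{m-2}{\alpha_*}>2s_0 .
\end{equation}

\begin{prop}\label{prop:RH} Let $m$ be admissible. If $\lap_pu=0$ in $B_1$ and $V=|\nabla u|^{s-1}\nabla u$, then
$$
\|DV\|_{L^m(B_{1/4})}\leq C(n,p,s,m)\|DV\|_{L^2(B_1)} .
$$
\end{prop}
\begin{proof} We may assume that $\delta=\|DV\|_{L^2(B_1)}$ is finite and, by homogeneity, that $\fint_{B_1}|V|^2=1$. Then $\|\nabla u\|_{C^\gamma(B_{3/4})}\leq C$. Choose $\alpha<\alpha_*$ so that the number $t$ given by $2t=sm-(m-2)/\alpha$ exceeds $s_0$. At the points of $B_{1/2}$ where $\nabla u\neq0$, estimate \eqref{eq:pointwise} gives $|D^2u|\leq C|\nabla u|^{1-1/\alpha}$, and so
$$
|DV|^m\leq C|\nabla u|^{m(s-1)+(m-2)(1-\frac1\alpha)}|D^2u|^2=C|\nabla u|^{2t-2}|D^2u|^2\leq C|DV_t|^2,
$$
where $V_t=|\nabla u|^{t-1}\nabla u$. By Lemma \ref{lem:weights}, $\|DV\|_{L^m(B_{1/4})}\leq C$. This proves the claim when $\delta\geq\delta_0$, for any fixed $\delta_0>0$.

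Suppose that $\delta<\delta_0$, and let $\bar V$ be the mean of $V$ over $B_1$. By Poincar\'e's inequality, $\|V-\bar V\|_{L^2(B_1)}\leq C\delta$. The modulus of continuity of $V$ in $B_{3/4}$ is under control. So, if $\delta_0$ is small, then $1/2\leq|\bar V|\leq1$ and $|V-\bar V|\leq1/4$ in $B_{1/2}$. Define $\xi$ by $|\xi|^{s-1}\xi=\bar V$. In $B_{1/2}$, every function $u-\xi\cdot x-c$ solves the linear equation \eqref{eq:nondiv}, with $e=\nabla u/|\nabla u|$ and zero right-hand side. The interior estimates for this equation and Poincar\'e's inequality give
$$
\|D^2u\|_{L^\infty(B_{1/4})}\leq C\|\nabla u-\xi\|_{L^2(B_{1/2})}\leq C\|V-\bar V\|_{L^2(B_{1/2})}\leq C\delta .
$$
Since $|DV|\leq C|D^2u|$ in $B_{1/4}$, the claim follows.
\end{proof}

\section{Proof of the main theorems}
We begin with the key lemma. It is essential that the approximation takes place at the level of $DV$, and that $\Lambda$ does not depend on $\e$.

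\begin{lemma}\label{lem:key} Let $m$ be admissible. There is $\Lambda=\Lambda(n,p,s,m)$ with the following property. For every $\e>0$ there is $\delta>0$ such that, if $\lap_pv=h$ in $B_1$ and
$$
\fint_{B_1}|DV|^2\leq1,\qquad\fint_{B_1}g^2\leq\delta,
$$
then some matrix field $G$ satisfies
$$
\|G\|_{L^m(B_{1/4})}\leq\Lambda,\qquad\int_{B_{1/4}}|DV-G|^2\leq\e .
$$
\end{lemma}
\begin{proof} Consider solutions $v_j$ with $\fint_{B_1}|DV_j|^2\leq1$ and $g_j\to0$ in $L^2(B_1)$. It is enough to show that a subsequence of $DV_j$ converges in $L^2(B_{1/4})$ to a field whose $L^m(B_{1/4})$ norm is at most a fixed $\Lambda$.

Let $e_j$ be the direction of $V_j$, let $\bar V_j$ be its mean over $B_1$, and put $W_j=V_j-\bar V_j$. After passing to a subsequence, $W_j\to W$ weakly in $W^{1,2}(B_1)$, strongly in $L^2(B_1)$ and a.e. We may also assume that one of two cases occurs.
\begin{enumerate}
\item[1)] $\bar V_j\to\xi\in\R^n$. Then $V_j\to V_0=W+\xi$, and we let $e_0$ be the direction of $V_0$.
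\item[2)] $|\bar V_j|\to\infty$, and $\bar V_j/|\bar V_j|$ tends to a constant unit vector $e_0$.
\end{enumerate}
In the first case $e_j\to e_0$ a.e.\ on $\{V_0\neq0\}$, while $DW=0$ a.e.\ on $\{V_0=0\}$. In the second case $e_j\to e_0$ a.e. Thus, in both cases,
\begin{equation}\label{eq:dir}
e_j\to e_0\quad\text{a.e. on the set }E=\{DW\neq0\}.
\end{equation}

By Lemma \ref{lem:system}, $\Pi_{e_j}DW_j\to0$ in $L^2(B_1)$. For a matrix field $\phi\in L^2(E)$, dominated convergence and \eqref{eq:dir} give $\Pi_{e_j}\phi\to\Pi_{e_0}\phi$ in $L^2(E)$. Hence
$$
\int_E\Pi_{e_0}DW:\phi=\lim_{j\to\infty}\int_EDW_j:\Pi_{e_j}\phi=\lim_{j\to\infty}\int_E\Pi_{e_j}DW_j:\phi=0 .
$$
So $\Pi_{e_0}DW=0$ a.e.\ in $B_1$. Using \eqref{eq:dir} once more, we find that
$$
\Pi_{e_j}D(W_j-W)=\Pi_{e_j}DW_j-(\Pi_{e_j}-\Pi_{e_0})DW\to0\quad\text{in }L^2(B_1).
$$
Inequality \eqref{eq:cacc}, applied to $W_j-W$ with the field $e_j$, now shows that $DW_j\to DW$ \emph{strongly} in $L^2(B_{1/4})$.

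It remains to bound $DW$ in $L^m(B_{1/4})$. We know that $\fint_{B_1}|DW|^2\leq1$.

\smallskip
\noindent{\bf Case 1).} We have $\nabla v_j\to|V_0|^{\frac1s-1}V_0$ in $L^p(B_1)$. Indeed, in the plane $V_j\to V_0$ in every $L^k$ with $k<\infty$, and for $n\geq3$ we have $p/s\leq2$. The limit is the gradient of some $u\in W^{1,p}(B_1)$. Apply Lemma \ref{lem:weights} to $V_0$ with $t=p-1$. It shows that the flux of $u$ is in $W^{1,2}_{\loc}$ and has a trace free derivative. So $u$ is $p$-harmonic, and Proposition \ref{prop:RH} gives the bound.

\smallskip
\noindent{\bf Case 2).} The condition $\Pi_{e_0}DW=0$ has constant coefficients, so it is inherited by the mollifications of $W$ and by all their derivatives. Repeated use of \eqref{eq:cacc} and the Sobolev embedding give $\|DW\|_{L^\infty(B_{1/4})}\leq C$.
\end{proof}

The next result contains the $L^q$ parts of both main theorems. We use the exit time form of the level set argument, due to Acerbi and Mingione \cite{AM07}.

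\begin{thm}\label{thm:Lq} Assume \eqref{eq:standing}. If $q$ is admissible and $\lap_pv=h\in L^q_{\loc}(\Omega)$, then $V\in W^{1,q}_{\loc}(\Omega)$ and \eqref{eq:CZ} holds with $C=C(n,p,q,s)$.
\end{thm}
\begin{proof} Replacing $v$ by $c\,v(x_0+rx)$ multiplies $DV$ and $g$ by the same factor. So we may take $R=1$. Fix an admissible $m>q$, and put $a=q/2$ and $b=m/2$. Let $T>1$ and $\e>0$ be parameters, let $\delta$ come from Lemma \ref{lem:key}, and set
$$
F=|DV|^2,\qquad f=g^2/\delta .
$$
For any matrix $G$, on the set $\{F>T\}$ we have $F\leq4|DV-G|^2+T^{1-b}(2|G|)^m$. After scaling, Lemma \ref{lem:key} therefore shows that, for every ball $B\subset B_2$ and every $\lambda>0$,
\begin{equation}\label{eq:local}
\fint_B(F+f)\leq\lambda\quad\Longrightarrow\quad\int_{\frac14B\cap\{F>T\lambda\}}F\leq C(\e+T^{1-b})\lambda|B| .
\end{equation}
Here $C$ does not depend on $T$ or $\e$.

Let $1\leq r_1<r_2\leq3/2$ and $d=(r_2-r_1)/20$, and let
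$$
\lambda>\lambda_0=\frac1{|B_d|}\int_{B_{3/2}}(F+f).
$$
If $x\in B_{r_1}$ and $d\leq r\leq20d$, the mean of $F+f$ over $B_r(x)$ is less than $\lambda$. So for almost every $x\in B_{r_1}$ with $F(x)>\lambda$ there is a largest radius $r_x<d$ at which this mean equals $\lambda$. The mean over $B_{20r_x}(x)$ is then at most $\lambda$. By Vitali's lemma we can select disjoint balls $B^i$ among the $B_{r_x}(x)$ such that the balls $5B^i$ cover almost all of $B_{r_1}\cap\{F>\lambda\}$. Since $\lambda|B^i|=\int_{B^i}(F+f)$, we have
$$
\frac\lambda2|B^i|\leq\int_{B^i\cap\{F>\lambda/4\}}F+\int_{B^i\cap\{f>\lambda/4\}}f .
$$
We apply \eqref{eq:local} to the balls $20B^i$ and sum over $i$:
$$
\int_{B_{r_1}\cap\{F>T\lambda\}}F\leq C(\e+T^{1-b})\Big(\int_{B_{r_2}\cap\{F>\lambda/4\}}F+\int_{B_{r_2}\cap\{f>\lambda/4\}}f\Big).
$$
For $L>0$ consider the finite quantity
$$
J(r)=\int_{B_r}F\min(F,L)^{a-1}=(a-1)\int_0^L\ell^{a-2}\int_{B_r\cap\{F>\ell\}}F\,dx\,d\ell .
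$$
Using the previous inequality with $\lambda=\ell/T$ when $\ell>T\lambda_0$, we obtain
$$
J(r_1)\leq(T\lambda_0)^{a-1}\int_{B_{3/2}}F+C(4T)^{a-1}(\e+T^{1-b})\Big(J(r_2)+\int_{B_{3/2}}f^a\Big).
$$
Since $b>a$, we can choose first $T$ and then $\e$ so that the factor in front of the last bracket is at most $1/2$. This fixes $\delta$, and
$$
J(r_1)\leq\frac12J(r_2)+\frac{C}{(r_2-r_1)^{n(a-1)}}\Big(\int_{B_{3/2}}(F+f)\Big)^a+\int_{B_{3/2}}f^a .
$$
The standard iteration lemma \cite[Lemma 6.1]{Giu03} removes the first term on the right. Letting $L\to\infty$, we arrive at
$$
\|DV\|_{L^q(B_1)}\leq C\|DV\|_{L^2(B_{3/2})}+C\|g\|_{L^q(B_{3/2})}.
$$
Now \eqref{eq:CZ} follows from Lemma \ref{lem:system} and from \eqref{eq:cacc} applied to $V-\xi$.
\end{proof}

We turn to bounded right-hand sides.

\begin{thm}\label{thm:infty} Assume \eqref{eq:standing} and $s\alpha_*>1$. If $\lap_pv=h\in L^\infty_{\loc}(\Omega)$, then \eqref{eq:BMO} holds. If in addition $s>1$, then $\nabla v\in C^{1/s}_{\loc}(\Omega)$.
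\end{thm}
\begin{proof} By scaling we may assume that $R=1$ and that $|\nabla v|\leq1$ and $|h|\leq1$ in $B_2$. Then $|g|\leq1$, and $\|DV\|_{L^2(B_1)}\leq C$ by \eqref{eq:cacc}. This takes care of balls of radius at least $1/2$. After a translation, it suffices to bound
$$
\phi(r)=\Big(\fint_{B_r}\Big|DV-\fint_{B_r}DV\Big|^2\Big)^{\frac12},\qquad r<\frac12,
$$
using only the bounds in $B_1$. Put $\alpha=1/s$. Then $\alpha<\alpha_*$ and $\alpha\leq1/(p-1)$, so Lemma \ref{lem:growth} applies. With $\rho=|V(0)|=|\nabla v(0)|^{1/\alpha}$ it gives
$$
\sup_{B_{2r}}|V|\leq C(\rho+r).
$$
Let $\tau$ be as in Corollary \ref{cor:rescale}. If $r\geq\tau\rho$, then \eqref{eq:cacc} yields $\fint_{B_r}|DV|^2\leq C$, and we are done.

For $r<\tau\rho$ we pass to the function $\tilde v$ of Corollary \ref{cor:rescale}. Its field is $V(\rho x)/\rho$, whose derivative is $DV(\rho x)$. So, dropping the tilde, we must bound $\phi(r)$ for $r<\tau$. We now know that, in $B_\tau$, $|g|\leq C$, $|e(x)-e(0)|\leq C|x|^\gamma$, and $\|DV\|_{L^k(B_\tau)}\leq C_k$ for all finite $k$. Put $\Pi=\Pi_{e(0)}$. By Lemma \ref{lem:system},
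$$
|\Pi DV|\leq C+C|x|^\gamma|DV| .
$$
H\"older's inequality with $k=n/\gamma$ gives $\fint_{B_r}|\Pi DV|^2\leq C$ for $r\leq\tau$.

The rest is Campanato's argument. By \eqref{eq:cacc}, $\int|D\varphi|^2\leq C\int|\Pi D\varphi|^2$ for $\varphi\in W^{1,2}_0(B_r)$. Let $Z$ minimize $\int_{B_r}|\Pi DZ|^2$ in $V+W^{1,2}_0(B_r)$. Then
$$
\fint_{B_r}|DV-DZ|^2\leq C\fint_{B_r}|\Pi DV|^2\leq C,
$$
and $Z$ solves the strongly elliptic system $\div(\Pi DZ)=0$, which has constant coefficients. The decay estimate for such systems \cite[Chapter 10]{Giu03} implies
$$
\phi(\theta r)\leq C\theta\,\phi(r)+C\theta^{-n/2},\qquad0<\theta<1,\quad r\leq\tau .
$$
Fixing $\theta$ with $C\theta\leq1/2$ and iterating, we see that $\phi$ is bounded. This proves \eqref{eq:BMO}.

Finally, let $s>1$, so that $\alpha<1$, and return to the original $v$. The inequality $|\nabla v(x)-\nabla v(0)|\leq C|x|^\alpha$ follows from Lemma \ref{lem:growth} when $|x|\geq\tau\rho$. When $|x|<\tau\rho$ it follows from the $W^{2,k}$ bound for $\tilde v$ and Morrey's embedding.
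\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}] In the plane $s_0=0$, and $\alpha_*=\kappa$ by Proposition \ref{prop:plane}. By \eqref{eq:adm}, a finite $q$ is thus admissible exactly when $s\kappa>1-2/q$. So (a) is Theorem \ref{thm:Lq}, and (b) is Theorem \ref{thm:infty}. The two examples in the introduction show that \eqref{eq:range} is necessary. For the corollary, take $s=p-1$ in (i) and (iii), and $s=1$ in (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}] If $\alpha_*\geq1/(p-1)$, then the left-hand side of \eqref{eq:adm} is at least $2(p-1)$, which exceeds $2s_0$. Every $q\in(2,\infty)$ is then admissible, and Theorem \ref{thm:Lq} applies. Conversely, suppose that \eqref{eq:CZ} holds for all such $q$. Let $u$ be an entire $p$-harmonic function with $|\nabla u(x)|\leq C(1+|x|)^\alpha$, where $\alpha<1/(p-1)$. Its flux satisfies
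$$
\|DV\|_{L^q(B_R)}\leq CR^{\frac nq-1+\alpha(p-1)},\qquad R\geq1 .
$$
For large $q$ the right-hand side tends to zero as $R\to\infty$, so $u$ is affine. This proves (a). Part (b) is Theorem \ref{thm:infty}, and part (c) is Proposition \ref{prop:gauss}.
\end{proof}

\end{document}
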